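\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Def}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\calO}{\mathcal O}\newcommand{\calH}{\mathcal H}\newcommand{\calX}{\mathcal X}
\newcommand{\eps}{\varepsilon}\newcommand{\pa}{\partial}\newcommand{\Lam}{\Lambda}
\newcommand{\gre}{\mathfrak e}
\newcommand{\even}{{\operatorname{even}}}\newcommand{\odd}{{\operatorname{odd}}}
\newcommand{\sn}{\operatorname{sn}}\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\Sp}{\operatorname{Sp}}\newcommand{\GSp}{\operatorname{GSp}}
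\newcommand{\SL}{\operatorname{SL}}\newcommand{\Or}{\operatorname{O}}
\newcommand{\Ker}{\operatorname{Ker}}\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Fr}{\operatorname{Fr}}\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Square classes of self-dual torsions]{Square classes of self-dual torsions and of central values of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the torsion of an orthogonal local system on a closed oriented manifold of dimension $4k+1$, and of a symplectic local system in dimension $4k+3$. We show that, modulo squares, it equals the torsion of a cycle of dimension $1$ or $3$ dual to the Stiefel-Whitney class $w_{4k}$. In the orthogonal case the rank is even, the discriminant is trivial, and the sign is ignored. In particular, this square class is a homotopy invariant. We then prove the formula of Abdurrahman and Venkatesh for the square class of the central value of an unramified symplectic $L$-function of a curve, with no assumptions on the monodromy and no congruence conditions. It follows from an identity between Galois characters which holds for curves over arbitrary fields.
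\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

\subsection{Complex valued torsions and their square roots}
Let $M$ be a closed connected oriented manifold of odd dimension $d$, and let $(F,\nabla)$ be an acyclic flat complex vector bundle over $M$. Denote by $\rho_\gre(F)$ its Farber-Turaev torsion \cite{FT} with respect to an Euler structure $\gre$, and by $c(\gre)\in H_1(M,\ZZ)$ the characteristic class of $\gre$. Braverman and Kappeler \cite{BK} use the refined analytic torsion to define a number $\tau_\nabla$, which agrees up to sign with the Burghelea-Haller torsion \cite{BH} when the latter exists. They prove that
\begin{equation}\label{E:BK}
 \tau_\nabla^{-1}\ =\ R\cdot\rho_\gre(F)^2\cdot\det\Mon_F\big(c(\gre)\big)^{-1},
\end{equation}
where $\Mon$ is the monodromy and $R$ is a locally constant function of $\nabla$ with $|R|=1$. For the Burghelea-Haller torsion the constant was determined by Su and Zhang \cite{SZ}.

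Thus the analytic torsion differs from a square by a factor which is localized on a $1$-cycle. Up to the constant, the right hand side of \eqref{E:BK} is the torsion of $F\oplus F^*$, the simplest example of a flat bundle with a parallel bilinear form. This raises the question of computing, modulo squares, the torsion of an arbitrary local system with such a form. The question makes sense over any field $K$. When $K$ is the function field of a variety of representations, it asks whether the torsion function has a square root. When $K=\RR$, it asks for the sign of the torsion, cf. \cite{Farber}. When $K$ is finite, it is the topological counterpart of a question about central values of $L$-functions, as was discovered by Abdurrahman and Venkatesh \cite{AV}. They answered it for symplectic local systems on $3$-manifolds.

\subsection{Self-dual local systems}\label{SS:selfdual}
Let $K$ be a field of characteristic different from $2$, and write $d=4k+m$ with $m\in\{1,3\}$. We call a local system $E$ of finite dimensional $K$-vector spaces {\em self-dual} in each of the following two cases.
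\begin{itemize}
\item[(S)] $m=3$, and $E$ is endowed with a parallel symplectic form.
\item[(O)] $m=1$, $E$ is endowed with a parallel symmetric bilinear form whose Gram determinant is a non-zero square, and $-1$ is a square in $K$.
\end{itemize}
In case (S) the torsion of an acyclic $E$ does not depend on any choices. In case (O) only its sign does, and the condition on $K$ makes the sign irrelevant. So in both cases we obtain a class
\[
 \sigma(M,E)\ \in\ K^*/K^{*2}.
\]
Poincar\'e duality allows one to define this class for non-acyclic $E$ as well, cf. Definition~\ref{D:sigma}.

\subsection{The localization theorem}
Set $\pi=\pi_1(M)$. A closed oriented $m$-manifold $Y$, possibly empty or disconnected, together with a map $Y\to B\pi$ is called {\em characteristic} if $[Y]$ and $w_{4k}(M)\cap[M]$ have the same image in $H_m(\pi,\FF_2)$. Such manifolds always exist, cf. Subsection~\ref{SS:Y}. Any local system on $M$ induces one on $Y$. Our first main result is the following.

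\begin{Thm}\label{T:loc}
Let $M$ be a closed connected oriented manifold of dimension $4k+m$, and let $Y$ be a characteristic $m$-manifold. Then, for every field $K$ and every self-dual local system $E$ of even rank,
\begin{equation}\label{E:loc}
 \sigma(M,E)\ =\ \sigma(Y,E).
\end{equation}
\end{Thm}

The proof is given in Section~\ref{S:loc}. For $m=1$ the right hand side is the spinor norm $\sn$ of the monodromy along $Y$. For $m=3$ it is the invariant which is expressed in \cite{AV} through an \'etale Chern class.

\begin{Cor}\label{C:top}
Let $E$ be an acyclic self-dual local system of even rank.

(i) In case (O), $\rho_\gre(E)\equiv\sn\Mon_E\big(c(\gre)\big)$ modulo squares.

(ii) The square class of $\rho_\gre(E)$ is a homotopy invariant of $(M,E)$.

(iii) Suppose $w_{4k}(M)=0$; this holds, for example, if $M$ is spin and $k$ is odd. Then $\rho_\gre(E)$ is a square. On any irreducible complex algebraic family of such local systems, $\rho_\gre$ is the square, and $\tau_\nabla$ the fourth power, of a rational function.
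\end{Cor}

For $E=F\oplus F^*$ the spinor norm in (i) is the determinant which appears in \eqref{E:BK}.

\subsection{Symplectic sheaves on curves}\label{SS:curves}
Let $\Lam$ be a finite field of odd characteristic $\ell$. We identify $\Lam^*/\Lam^{*2}$ with $\FF_2$ and write it additively. The group $H^3(\Sp_{2r}(\Lam),\FF_2)$ has a unique non-zero element $\theta$, and this element extends to the group $\GSp_{2r}(\Lam)$ of symplectic similitudes.

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a field $F$ of characteristic different from $\ell$, and let $\bar X$ be its base change to a separable closure. By a {\em symplectic sheaf} we mean a locally constant \'etale sheaf $V$ of $\Lam$-vector spaces of rank $2r$ with a perfect alternating pairing $V\otimes V\to\Lam(1)$. It has a characteristic class $\theta(V)\in H^3(X,\FF_2)$. Integrating over $X$ we obtain a quadratic Galois character
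\[
 \int_X\theta(V)\ \in\ H^1(F,\FF_2),
\]
cf. Subsection~\ref{SS:defect}. If $F$ has characteristic $2$, then $H^3(X,\FF_2)=0$, and the integral is understood to be zero. The Galois group also acts on $H^1(\bar X,V)$, preserving the symmetric cup product pairing. Let $\kappa\in H^1(F,\FF_2)$ denote the square class of the character $\Lam(1)$. Our second main result is the following.

\begin{Thm}\label{T:curve}
For every $F$, $X$ and $V$ as above,
\begin{equation}\label{E:curve}
 \sn H^1(\bar X,V)\ +\ \det H^0(\bar X,V)\ =\ r(g-1)\,\kappa\ +\ \int_X\theta(V)
 \qquad\text{in}\quad H^1(F,\FF_2).
\end{equation}
\end{Thm}

The proof is given in Section~\ref{S:curve}.

\subsection{Central values of $L$-functions}
Suppose now that $F=\FF_q$, so that $H^1(F,\FF_2)=\FF_2$. Let $\Fr$ be the geometric Frobenius. The central value of the $L$-function of $V$ is
\[
 L(X,V)\ =\ \prod_{i=0}^2\det\big(1-\Fr\,|\,H^i(\bar X,V)\big)^{(-1)^{i+1}}.
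\]

\begin{Thm}\label{T:L}
If $1$ is not an eigenvalue of\/ $\Fr$ on $H^\bullet(\bar X,V)$, then $q^{r(g-1)}L(X,V)$ is a square in $\Lam$ if and only if\/ $\int_X\theta(V)=0$.
\end{Thm}

If $\Lam$ contains a square root of $q$, a representation $\pi_1(X)\to\Sp_{2r}(\Lam)$ gives a symplectic sheaf after the twist by $q^{-1/2}$. In this case Theorem~\ref{T:L} is the formula proposed by Abdurrahman and Venkatesh. They proved it in \cite{AV} under additional hypotheses: the geometric monodromy group is all of $\Sp_{2r}(\Lam)$, the number $q$ is prime to the order of this group, and $q$ and $|\Lam|$ satisfy congruences modulo $8$. Without these hypotheses the formula applies to almost all reductions of an Artin representation, and we obtain a direct comparison between central values and torsions.

\begin{Cor}\label{C:Artin}
Let $K$ be a number field containing $\sqrt q$, let $G\subset\Sp_{2r}(K)$ be a finite group, and let $\alpha:\pi_1(X)\to G$ be a continuous homomorphism with $L(\alpha,\frac12)\ne0$.

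(i) If $q$ is even, then $L(\alpha,\frac12)$ is a square in $K$.

(ii) Let $q$ be odd. Suppose $Y\to BG$ is a closed oriented $3$-manifold such that $\langle x,[Y]\rangle=\int_X\alpha^*x$ for all $x\in H^3(G,\FF_2)$. Then the square class of $L(\alpha,\frac12)$ is $\sigma(Y,K^{2r})$.
\end{Cor}

\subsection{The method and its relation to earlier work}
In dimension $3$, the invariant $\sigma$, its bordism invariance and its computation are due to Abdurrahman and Venkatesh; we reprove the part that we need, with a normalization which avoids signs. Our computation in higher dimensions is in the spirit of the formulas for semicharacteristics of Lusztig, Milnor and Peterson \cite{LMP} and of Davis and Milgram \cite{DaMi}.

We also take from \cite{AV} the idea that the topological theorem and the connectedness of a Hurwitz stack determine the arithmetic formula up to a character of the ground field. Our contribution is to show that the error term does not change when a curve is glued into a nodal curve and then smoothed. This moves an arbitrary pair $(X,V)$ into the range where the Hurwitz stack is connected. It also shows that the unknown character may be computed on $\PP^1$.

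\begin{Rem}
We do not determine the sign in case (O). On the arithmetic side we treat neither ramified sheaves nor varieties of higher dimension.
\end{Rem}

\section{The Square Class of the Torsion}\label{S:sigma}

In this section we define $\sigma(M,E)$ and prove that it is a bordism invariant. Set $\eps=(-1)^{(d-1)/2}$, so that the form on $E$ is $\eps$-symmetric. Manifolds need not be connected, and in case (O) the rank of $E$ may be odd.

\subsection{The torsion of a finite dimensional complex}\label{SS:torsion}
A {\em based complex} is a bounded complex $(C,\pa)$ of finite dimensional $K$-vector spaces with a volume form on each $C^i$. In case (S) we require all $C^i$ to have even dimension. Then neither reordering summands nor multiplying them by $-1$ affects a volume form. In case (O) volume forms and determinants are taken up to sign.

Assume that $\chi(C)=0$. Choose a graded decomposition $C=B\oplus H\oplus L$ with $B=\IM\pa$ and $B\oplus H=\Ker\pa$, and identify $H$ with the cohomology. Given an isomorphism $\iota:H^\even\to H^\odd$, let $T_\iota:C^\even\to C^\odd$ be the direct sum of
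\[
 \pa^{-1}:B^\even\to L^\odd,\qquad \iota:H^\even\to H^\odd,\qquad \pa:L^\even\to B^\odd.
\]
Set $\tau(C,\iota)=\det T_\iota$. Two decompositions differ by a unipotent automorphism which intertwines the maps $T_\iota$, so this number does not depend on the decomposition. For acyclic $C$ it is the usual torsion or its inverse, depending on conventions.

A short exact sequence of complexes with acyclic quotient splits. Hence $\tau$ is multiplicative for such sequences, provided the volume forms are compatible. We call a quasi-isomorphism {\em simple} if its cone has torsion $1$. Applying multiplicativity to the two ends of the mapping cylinder, we see that simple quasi-isomorphisms preserve $\tau(C,\iota)$.

\subsection{Complexes with a pairing}
Suppose $\beta:C^i\times C^{d-i}\to K$ are pairings such that
\begin{equation}\label{E:beta}
 \beta(x,y)=\eps\,\beta(y,x),\qquad \beta(\pa x,y)+(-1)^{|x|}\beta(x,\pa y)=0.
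\end{equation}
Define a pairing between $C^\even$ and $C^\odd$ by
\[
 \langle x,y\rangle\ =\ (-1)^j\beta(x,y),\qquad x\in C^{2j}.
\]
We say that $\iota$ is {\em admissible} if the Gram determinant of the bilinear form $\langle x,\iota x'\rangle$ on $H^\even$ is a non-zero square. If $\beta$ is perfect on cohomology, then admissible maps exist, and they all give the same class $\tau(C,\iota)$ modulo squares.

\begin{Lem}\label{L:Pf}
Suppose that $\beta$ is perfect on $C$ itself and that the volume forms on $C^\even$ and $C^\odd$ are dual to each other. Then $\dim H^\even\equiv\dim C^\even$ modulo $2$, and $\tau(C,\iota)$ is a square for admissible $\iota$.
\end{Lem}

\begin{proof}
Let $x\in C^{2j}$ and $x'\in C^{2j'}$ with $2j+2j'=d-1$. Then $\beta(x,\pa x')=-\eps\beta(x',\pa x)$ and $(-1)^{j+j'}=\eps$. Hence the form $\langle x,\pa x'\rangle$ on $C^\even$ is alternating. Similarly, let $y\in C^{2j-1}$ and $y'\in C^{2j'-1}$ with $2j+2j'=d+1$. Then $\beta(\pa y,y')=\eps\beta(\pa y',y)$ and $(-1)^{j+j'}=-\eps$. Hence the form $\langle\pa y,y'\rangle$ on $C^\odd$ is alternating too.

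Identify $C^\odd$ with the dual of $C^\even=B^\even\oplus H^\even\oplus L^\even$. By what we have just shown, the dual summands can be taken as $L^\odd$, $H^\odd$ and $B^\odd$ respectively. The form $\langle x,T_\iota x'\rangle$ is then block diagonal, and its Gram determinant is $\tau(C,\iota)$. Its blocks on $B^\even$ and $L^\even$ are alternating and non-degenerate, so they have even size and square determinant.
\end{proof}

\subsection{The definition of the invariant}
Give the fibers of $E$ the volume form for which a symplectic basis, respectively a basis with Gram determinant $1$, has volume $1$. A smooth triangulation of $M$, with ordered vertices, gives a based complex $C(M,E)$. Using the form on $E$ in the cup product, set
\begin{equation}\label{E:cup}
 \beta(x,y)\ =\ \tfrac12\,\big\langle\,x\cup y+\eps(-1)^{|x||y|}\,y\cup x,\ [M]\,\big\rangle.
\end{equation}
This pairing satisfies \eqref{E:beta} and induces Poincar\'e duality on cohomology.

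\begin{Def}\label{D:sigma}
The class $\sigma(M,E)\in K^*/K^{*2}$ is the class of $\tau(C(M,E),\iota)$ for an admissible $\iota$. We also set $h(M,E)=\dim H^\even(M,E)$.
\end{Def}

The elements of $\pm\pi_1(M)$ preserve the volume form on the fiber. Therefore simple homotopy equivalences induce simple quasi-isomorphisms, and $\sigma$ is independent of the triangulation, cf. \cite{Milnor}. We record its formal properties.
\begin{itemize}
\item[(a)] $\sigma$ is multiplicative for disjoint unions and for orthogonal sums.
\item[(b)] If $p:M'\to M$ is a finite covering, then $\sigma(M,p_*E')=\sigma(M',E')$. Indeed, the two based complexes and their pairings coincide.
\item[(c)] In case (S), if the monodromy lies in $\{\pm1\}$, then $h$ is even and $\sigma$ is trivial. Indeed, here $C(M,E)=C'\otimes K^2$. Any $\iota=\iota'\otimes1$ is admissible, and $T_\iota=T_{\iota'}\otimes1$.
\item[(d)] If $M$ is a fiber bundle over a closed manifold $N$ with connected fiber $\Phi$, and $E|_\Phi$ is acyclic, then $\sigma(M,E)=\sigma(\Phi,E)^{\chi(N)}$. To see this, filter $M$ by the preimages of the cells of $N$. For the same reason the torsion of such a bundle over a compact manifold with boundary is given by the same formula.
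\end{itemize}

\begin{Prop}\label{P:bordism}
If $M=\pa W$, with $W$ compact and oriented, and $E$ extends over $W$ together with its form, then $\sigma(M,E)$ is trivial. In case (S), moreover, $h(M,E)$ is even.
\end{Prop}

\begin{proof}
Set $A=C(W,M;E)$. Let $\gamma$ be the pairing on $C(W,E)$ given by \eqref{E:cup} with $[W]$ in place of $[M]$. Then $\gamma(b,b')=\eps(-1)^{|b||b'|}\gamma(b',b)$, and
\begin{equation}\label{E:Stokes}
 \gamma(\pa b,b')+(-1)^{|b|}\gamma(b,\pa b')\ =\ \beta(b|_M,b'|_M).
\end{equation}
Let $A^\vee$ be the complex with terms $(A^{d+1-i})^*$, the dual volume forms, and differential $(\pa f)(a)=(-1)^{|a|+1}f(\pa a)$. The map $p(b)=\gamma(\cdot,b)$ from $C(W,E)$ to $A^\vee$ is the Poincar\'e-Lefschetz duality map, up to homotopy and signs. It is a simple quasi-isomorphism, cf. \cite[Th.~2.1]{Wall2}.

The cone of the inclusion $A\to C(W,E)$ therefore has simple quasi-isomorphisms both to $C(M,E)$ and to the complex
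\[
 D^i\ =\ A^{i+1}\oplus(A^{d+1-i})^*,\qquad \pa(a,f)=(-\pa a,\ \pa f-pa).
\]
On $D$ we have the perfect pairing
\[
 \beta_D\big((a,f),(a',f')\big)\ =\ f'(a)+\eps f(a').
\]
It satisfies the first identity in \eqref{E:beta}. In the second one, for an element of degree $i$, the terms containing $f$ and $f'$ cancel. What remains is $-\eps\gamma(a',a)-(-1)^i\gamma(a,a')$, and this is zero because $|a|\equiv|a'|\equiv i+1$ modulo $2$.

The class of a cocycle $b|_M$ corresponds to the class of $(\pa b,pb)\in D$. By \eqref{E:Stokes}, the pairings $\beta_D$ and $\beta$ agree on cohomology. It remains to apply Lemma~\ref{L:Pf} to $D$.
\end{proof}

\subsection{The spinor norm}\label{SS:sn}
Let $u$ be an isometry of a non-degenerate symmetric bilinear space $(H,b)$, and set $N=\Ker(1-u)$. The image of $1-u$ is $N^\perp$, so $b((1-u)x,y)$ is a non-degenerate bilinear form on $H/N$. The square class of its Gram determinant is the {\em spinor norm} $\sn(u)$. It is a homomorphism on the orthogonal group, cf. \cite[Ch.~11]{Taylor}. If $u$ preserves a totally isotropic subspace $W$, then
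\begin{equation}\label{E:parabolic}
 \sn(u)\ =\ \det(u|W)\cdot\sn(u|W^\perp/W).
\end{equation}
We write $\det b$ for the square class of the Gram determinant of $b$.

\begin{Lem}\label{L:torus}
(i) In case (O), $\sigma(S^1,E)$ is the spinor norm of the monodromy.

(ii) In case (S), let a $3$-manifold $M$ fiber over $S^1$ with fiber $\Sigma$. Assume that $H^0(\Sigma,E)=0$ and that $h(M,E)$ is even. Let $u$ be the monodromy on $H=H^1(\Sigma,E)$ and let $b$ be the cup product form. Then $\sigma(M,E)=\det b\cdot\sn(u)$.
\end{Lem}

\begin{proof}
In both cases $C(M,E)$ may be replaced by the two-term complex $1-u:H\to H$, with the same volume form on both terms. In (i), $H$ is the fiber of $E$. In (ii), we use the cone of the monodromy minus the identity on $C(\Sigma,E)$. The acyclic summand of $C(\Sigma,E)$ occurs in it twice, with opposite parities, and does not contribute; also $\dim H$ is even.

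Poincar\'e duality between the kernel $N$ and the cokernel $H/N^\perp$ is given by $\pm b$. The sign is irrelevant, since either $-1$ is a square or $\dim N=h(M,E)$ is even. Choose a complement $L$ to $N$, and represent the cokernel by $L^\perp$. Then $\sigma(M,E)$ is the determinant of a map $T$ which equals $1-u$ on $L$ and sends $N$ to $L^\perp$. The form $b(Tx,y)$ is block diagonal on $L\oplus N$. Its first block has determinant $\sn(u)$, and the second has square determinant by admissibility. Thus $\det T\cdot\det b\equiv\sn(u)$.
\end{proof}

\section{Proof of the Localization Theorem}\label{S:loc}

We reduce Theorem~\ref{T:loc} to local systems of rank two over a finite field, and then check it on generators of a bordism group.

\subsection{Existence of characteristic manifolds}\label{SS:Y}
The Wu classes $v_i$ of $M$ vanish for $i>2k+1$, and also for odd $i$, since $M$ is oriented. Hence $w_{4k}=v_{2k}^2$. This is a polynomial in the classes $w_i^2$, which are the reductions of the Chern classes of $TM\otimes\CC$. So $w_{4k}\cap[M]$ is the reduction of a class in $H_m(M,\ZZ)$. As $m\le3$, that class is represented by a closed oriented manifold $Y\to M$.

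\subsection{Reduction to finite fields}
Fix decompositions and admissible maps $\iota$ for $C(M,E)$ and $C(Y,E)$. There is a finitely generated regular subring $R\subset K$ containing $1/2$ over which $E$ and all these data are defined, with free summands and invertible determinants. In case (O) we include $\sqrt{-1}$ in $R$. The ratio of the two torsions is a unit $a\in R^*$, and its image in each finite residue field of $R$ is the corresponding ratio for the reduction of $E$. If $a$ is not a square in the fraction field, then by the Chebotarev theorem \cite{Serre} it is a non-square in some finite residue field. So it suffices to treat a finite field $K=\Lam$. From now on square classes are written additively.

\subsection{The class $\theta$}\label{SS:theta}
Let $G_r$ be the structure group of a self-dual local system of rank $2r$. In case (O) it is the split group $\Or_{2r}(\Lam)$, and we let $\theta\in H^1(G_r,\FF_2)$ be the spinor norm. In case (S) it is $\Sp_{2r}(\Lam)$, and we use the following facts from \cite{FP}:
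\begin{itemize}
\item $H^1(G_r,\FF_2)=H^2(G_r,\FF_2)=0$, and $H^3(G_r,\FF_2)$ has a unique non-zero element $\theta$, which remains non-zero on $G_1=\SL_2(\Lam)$.
\item $H^\bullet(G_1,\FF_2)$ is the tensor product of the exterior algebra on $\theta$ and the polynomial algebra on a class of degree $4$. The latter class restricts non-trivially to the center $\{\pm1\}$.
\end{itemize}
Theorem~\ref{T:loc} follows by applying the next proposition to $M$ and to $Y$.

\begin{Prop}\label{P:finite}
For a self-dual local system $E$ of even rank over $\Lam$,
\begin{equation}\label{E:finite}
 \sigma(M,E)\ =\ \big\langle\,\theta(E)\cup w_{4k}(M),\,[M]\,\big\rangle.
\end{equation}
If $d=3$, then $h(M,E)$ is even.
\end{Prop}

Denote by $\Delta(M,E)$ the difference of the two sides of \eqref{E:finite}. By Proposition~\ref{P:bordism} it defines a homomorphism $\Omega_d(BG_r)\to\FF_2$ on the oriented bordism group.

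\subsection{The case $k=0$}\label{SS:k=0}
For $d=1$ this is Lemma~\ref{L:torus}(i). For $d=3$, the classes $\sigma$ and $h$ modulo $2$ are homomorphisms on $\Omega_3(BG_r)=H_3(G_r,\ZZ)$, so they are multiples of $\theta$. By (a) and (c), it suffices to find one acyclic example of rank two on which both $\theta$ and $\sigma$ are non-zero.

A Sylow $2$-subgroup $Q\subset\SL_2(\Lam)$ is a generalized quaternion group, of order $2^n$, say. Embed it in the unit quaternions, set $\Phi=S^3/Q$, and let $E$ be the tautological local system of rank two. It is acyclic, since $-1\in Q$. Both restriction to $Q$ and pullback from $BQ$ to $\Phi$ are injective on $H^3$. Hence $\langle\theta(E),[\Phi]\rangle\neq0$.

The Hopf action makes $\Phi$ a Seifert manifold over $S^2$ with three exceptional fibers. The monodromy along a regular fiber is $-1$. Along the exceptional fibers it is given by two elements of order $4$ and an element $x$ of order $2^{n-1}$. A circle with monodromy $y$ has torsion $\det(1-y)=2-\operatorname{tr}y$. Cutting out neighborhoods of the exceptional fibers and using (d), we find that the torsion of $\Phi$ is
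\[
 4^{-1}\cdot2\cdot2\cdot(2-\operatorname{tr}x)\ =\ 2-\operatorname{tr}x.
\]
Suppose that $2-\operatorname{tr}x=s^2$. Then $y=(1-x)/s$ lies in $\SL_2(\Lam)$ and $y^2=-x$. So $y$ has order $2^n$, which is impossible as $Q$ is not cyclic. Hence $\sigma(\Phi,E)\ne0$.

\subsection{Reduction to rank two}
By the case $k=0$ we have $\Delta(M,E)=\sigma(M,E)+\sigma(Y,E)$, where $Y\to M$ is as in Subsection~\ref{SS:Y}. The pullback of $Y$ to a finite covering $M'$ is dual to $w_{4k}(M')$. Hence $\Delta$ has properties (a) and (b), and it vanishes in the situation of (c).

In the rest of the proof all homology and bordism groups are localized at $2$. We use the isomorphism, natural in the space $Z$,
\begin{equation}\label{E:split}
 \Omega_d(Z)\ \simeq\ \bigoplus_{i+j=d}H_i(Z,\Omega_j),
\end{equation}
which splits the bordism spectral sequence, and the fact that the torsion of $\Omega_j$ has exponent $2$, cf. \cite{Wall1,CF}.

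The wreath product $G_1\wr S_r$ has odd index in $G_r$. Indeed, if $2^a$ is the $2$-part of $|G_1|$, then the $2$-part of $|G_r|$ is that of $2^{ar}r!$; in case (O) this uses $|\Lam|\equiv1$ modulo $4$. By \eqref{E:split}, every class in $\Omega_d(BG_r)$ comes from this subgroup. It is therefore represented by a local system $p_*E'$, where $p$ is an $r$-fold covering and $E'$ has rank two. By (b), we may assume that $r=1$.

\begin{Lem}\label{L:bundle}
Let $p:M\to N$ be a bundle with connected fiber $\Phi$ of dimension $m$, on which $E$ is acyclic. Suppose that either $m=1$, or $m=3$ and the vertical tangent bundle is spin. Then $\Delta(M,E)=0$. For $m=1$ the rank of $E$ may be odd.
\end{Lem}

\begin{proof}
We may assume that $k\ge1$. We claim that $w_{4k}(M)=p^*w_{4k}(N)$. For $m=3$ this holds because a spin bundle of rank three has trivial Stiefel-Whitney classes. For $m=1$ the orientability of $M$ gives $w(M)=p^*\big(w(N)(1+w_1(N))\big)$. On $N$, Wu's formula gives $w_{4k-1}=Sq^{2k-1}v_{2k}=Sq^1Sq^{2k-2}v_{2k}$. Hence $w_1w_{4k-1}=Sq^1w_{4k-1}=0$, and the claim follows.

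Thus $w_{4k}(M)$ is dual to $\chi(N)[\Phi]$. The lemma now follows from (d) and the case $k=0$.
\end{proof}

\subsection{The symplectic case}
By Subsection~\ref{SS:theta}, the reduced $2$-local homology of $G_1$ is concentrated in degrees $4i-1$. There it is generated by the space form $S^{4i-1}/Q$, where $Q$ acts diagonally on $\mathbb H^i$. The groups $H_{4i}(G_1,\FF_2)$ come from the center. Hence $\Omega_d(BG_1)$ is generated by classes with monodromy in $\{\pm1\}$ and by products $(S^{4i-1}/Q)\times N$.

On classes of the first kind $\Delta$ vanishes by (c). A product of the second kind fibers over $\mathbb{HP}^{i-1}\times N$ with fiber $S^3/Q$. Its vertical tangent bundle is associated to the adjoint representation of $Q\subset\operatorname{SU}(2)$, so it is spin, and Lemma~\ref{L:bundle} applies.

\subsection{The orthogonal case}
Here $G_1$ is a dihedral group of order $2(|\Lam|-1)$. Embed it in the compact group $\Or(2)$, so that the subgroup $A=\{\pm1\}^2$ of diagonal matrices in an orthonormal basis goes to the diagonal subgroup.

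First consider a class in $\Omega_d(BA)$. Then $E=L_1\oplus L_2$ with $L_i$ of rank one. So it suffices to show that $\Delta(M,L)$ is the same for all $L$ of rank one, that is, that $\Delta$ vanishes on the reduced bordism group of $B\{\pm1\}=\RR P^\infty$. Passing to a hypersurface $N$ dual to $w_1(L)$ identifies this group with the unoriented bordism group in dimension $d-1$. The inverse map sends $N$ to the projective bundle $P(\det TN\oplus\RR)\to N$ with its tautological line bundle. The monodromy along the fibers is $-1$, so Lemma~\ref{L:bundle} applies.

Now let $z\in\Omega_d(BG_1)$ be arbitrary. After subtracting a class with trivial monodromy we may assume that $z$ is torsion. The map $BA\to B\Or(2)$ is surjective on homology with coefficients in $\FF_2$. The torsion of $H_\bullet(B\Or(2),\ZZ)$ has exponent $2$, so it is the image of the Bockstein map, and it also comes from $BA$. By \eqref{E:split}, after subtracting a class from $BA$ we may assume that $z$ maps to zero in $\Omega_d(B\Or(2))$.

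The map $BG_1\to B\Or(2)$ is the unit circle bundle of a plane bundle, with fiber $\Or(2)/G_1$. By the Gysin sequence in bordism, $z$ is represented by the pullback of this circle bundle to a closed manifold of dimension $d-1$. The monodromy along its fiber generates the rotation subgroup of $G_1$, and thus has no eigenvalue $1$. Lemma~\ref{L:bundle} gives $\Delta(z)=0$. Proposition~\ref{P:finite} and Theorem~\ref{T:loc} are proven. \hfill$\square$

\section{Proof of the Formula for Curves}\label{S:curve}

In this section we deduce Theorem~\ref{T:curve} from the case $d=3$ of Proposition~\ref{P:finite}. We use the standard theorems on specialization of fundamental groups and on base change from \cite{SGA1,SGA4}.

\subsection{The defect}\label{SS:defect}
The extension $\GSp_{2r}(\Lam)=\Sp_{2r}(\Lam)\rtimes\Lam^*$ splits, and the subgroup has no cohomology with coefficients in $\FF_2$ in degrees $1$ and $2$. Hence $\theta$ extends to $\GSp_{2r}(\Lam)$, uniquely modulo classes pulled back from $\Lam^*$. We fix such an extension.

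Let $f:\calX\to S$ be a proper flat family of curves, with $2\ell$ invertible on $S$. For $n=2$ and $n=\ell$ there is a trace map $R^2f_*\ZZ/n(1)\to\ZZ/n$, cf. \cite[Exp.~XVIII, \S1.1]{SGA4}. It commutes with base change, and on a reduced fiber it is computed on the normalization. In particular, we get a map
\[
 \int:\ H^3(\calX,\FF_2)\ \longrightarrow\ H^1(S,\FF_2).
\]
It annihilates classes pulled back from $S$. So $\int\theta(V)$ does not depend on the extension of $\theta$. By the K\"unneth formula it is additive in $V$.

For a smooth projective curve $X$ over $F$, not necessarily geometrically connected, set
\[
 \delta(X,V)\ =\ \sn H^1(\bar X,V)+\det H^0(\bar X,V)+r\chi(\calO_X)\,\kappa+\int_X\theta(V).
\]
Denote by $e(X,V)$ the square class of $(-1)^{\dim H^0(\bar X,V)}\det b$, where $b$ is the cup product form on $H^1(\bar X,V)$. We will prove that
\begin{equation}\label{E:goal}
 \delta(X,V)=0,\qquad e(X,V)=0
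\end{equation}
for geometrically connected $X$. The first equality is Theorem~\ref{T:curve}. Both invariants are additive for disjoint unions and for orthogonal sums, and are compatible with extensions of $F$.

Note that a Galois module $U$ with a perfect alternating pairing to $\Lam(1)$ satisfies
\begin{equation}\label{E:det}
 \det U\ =\ \tfrac12\dim U\cdot\kappa.
\end{equation}
It follows that {\em \eqref{E:goal} holds for $X=\PP^1_{F'}$}, where $F'$ is a finite separable extension of $F$. Indeed, in this case $V$ is pulled back from $\Spec F'$, so $H^1$ and the integral vanish, and \eqref{E:det} applies to $H^0$.

\subsection{Preliminary reductions}
If $F$ has positive characteristic, lift $X$ to a smooth projective curve $\calX$ over a complete discrete valuation ring with residue field $F$ and fraction field $F_0$ of characteristic zero. The sheaf $V$ extends to $\calX$, and the two geometric fibers have the same cohomology. Therefore the defect of the generic fiber is the image of $\delta(X,V)$ under the injection $H^1(F,\FF_2)\to H^1(F_0,\FF_2)$, and $e$ is unchanged. This is also true in characteristic $2$. There $H^3(\calX,\FF_2)=H^3(X,\FF_2)=0$, by proper base change and the Artin-Schreier sequence, so $\theta(V)$ vanishes on the generic fiber.

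Hence we may assume that $F$ has characteristic zero, and then that it is a finitely generated subfield of $\CC$. Replacing $V$ by $V^{\oplus3}$ does not change $\delta$ and $e$. So we may also assume that $r\ge3$. In this case
\begin{equation}\label{E:H2}
 H_2(\Sp_{2r}(\Lam),\ZZ)=0,
\end{equation}
cf. \cite{Steinberg}.

\subsection{Smoothing a nodal curve}
Let $X_0$ be a geometrically connected projective nodal curve over $F$, with a symplectic sheaf $V$, and let $\tilde X$ be its normalization. Choose a flat projective deformation $\calX$ of $X_0$ over $F[[t]]$ with smooth generic fiber $X_\eta$, cf. \cite[\S1]{DeMu}. The sheaf $V$ extends uniquely to $\calX$. The specialization map of geometric fundamental groups is surjective. Hence $V$ has the same geometric monodromy group on $X_\eta$ as on $X_0$.

\begin{Lem}\label{L:glue}
The class $\delta(X_\eta,V)$ is the image of $\delta(\tilde X,V)$ under the injection $H^1(F,\FF_2)\to H^1(F((t)),\FF_2)$. Moreover, $e(X_\eta,V)=e(\tilde X,V)$.
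\end{Lem}

\begin{proof}
Write $H^i_0$, $\tilde H^i$ and $H^i_\eta$ for the geometric cohomology of $V$ on $X_0$, $\tilde X$ and $X_\eta$. Let $n$ be the number of geometric nodes, so that
\begin{equation}\label{E:chi}
 \chi(\calO_{X_\eta})\ =\ \chi(\calO_{\tilde X})-n.
\end{equation}
The normalization gives exact sequences of Galois modules
\begin{gather*}
 0\to H^0_0\to\tilde H^0\to U\to W\to0,\\
 0\to W\to H^1_0\to\tilde H^1\to0.
\end{gather*}
Here $U$ is the sum of the stalks of $V$ at the nodes, each twisted by the sign of the permutation of the two branches. By \eqref{E:det},
\begin{equation}\label{E:detW}
 \det W\ =\ rn\kappa+\det\tilde H^0+\det H^0_0.
\end{equation}

Since specialization is surjective on fundamental groups, $H^0_0=H^0_\eta$ and $H^1_0\subset H^1_\eta$. By the properties of the trace map, the restriction of the cup product form to $H^1_0$ is the pullback of the form on $\tilde H^1$. In particular, $W$ is totally isotropic and $H^1_0\subset W^\perp$. On a smooth curve we have $\dim H^1=2\dim H^0-4r\chi(\calO)$. Together with \eqref{E:chi}, this gives $\dim H^1_\eta=\dim\tilde H^1+2\dim W$. Hence $W^\perp=H^1_0$ and $W^\perp/W=\tilde H^1$.

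From \eqref{E:parabolic} and \eqref{E:detW} we now obtain
\[
 \sn H^1_\eta+\det H^0_\eta\ =\ \sn\tilde H^1+\det\tilde H^0+rn\kappa.
\]
The class $\int\theta(V)$ of the whole family lies in $H^1(F[[t]],\FF_2)=H^1(F,\FF_2)$, and on the special fiber it is computed on $\tilde X$. With \eqref{E:chi}, this proves the first assertion.

Finally, $H^1_\eta$ is the orthogonal sum of $\tilde H^1$ and $\dim W$ hyperbolic planes, and $\dim W\equiv\dim\tilde H^0+\dim H^0_\eta$ modulo $2$. This proves the second assertion.
\end{proof}

\subsection{Enlarging the genus and the monodromy}\label{SS:enlarge}
Let $(X,V)$ be as in Theorem~\ref{T:curve}. Choose a closed point $x\in X$ with residue field $F_1$, and attach $\PP^1_{F_1}$ to $X$ at $x$. Extend $V$ to this line as the pullback of the stalk $V_x$. Let $F_2$ be a finite extension of $F_1$ over which $V_x$ is trivial. The line has infinitely many closed points with residue field $F_2$. Choose $s$ pairs of them, and glue the points of each pair into a node. Identify the two stalks of $V$ at the $i$-th node by an element $a_i\in\Sp_{2r}(\Lam)$, chosen so that $a_1,\dots,a_s$ generate this group.

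The normalization of the resulting curve is $X\sqcup\PP^1_{F_1}$. By Lemma~\ref{L:glue}, its smoothing $X_\eta$ has the same invariants $\delta$ and $e$ as $X$. The geometric monodromy group on $X_\eta$ is $\Sp_{2r}(\Lam)$, and the genus $g+s[F_2:F]$ of $X_\eta$ can be made arbitrarily large.

Apply the same construction to $\PP^1_F$ with the sheaf $(\Lam\oplus\Lam(1))^{\oplus r}$. Here we may in addition glue any number of pairs of rational points, using the identity map on the stalks. So for every sufficiently large $g'$ we obtain a curve $Z_{g'}$ of genus $g'$ over $F((t))$, with a symplectic sheaf whose geometric monodromy group is $\Sp_{2r}(\Lam)$, and for which $\delta=0$.

\subsection{Proof of Theorem~\ref{T:curve}}
Let $g'$ be the genus of $X_\eta$. Let $\calH$ be the stack over $F$ which classifies smooth projective curves of genus $g'$ together with a symplectic sheaf whose geometric monodromy group is $\Sp_{2r}(\Lam)$. It is a $\{\pm1\}$-gerbe over a finite \'etale covering of the moduli stack of curves.

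Dunfield and Thurston \cite[\S6]{DT} proved the following. For a finite group $G$ and a closed oriented surface $\Sigma$ of sufficiently large genus, two epimorphisms $\pi_1(\Sigma)\to G$ lie in the same orbit of the mapping class group as soon as they define the same class in $H_2(G,\ZZ)$. We choose $g'$ so large that this theorem applies and that $Z_{g'}$ exists. By \eqref{E:H2}, the stack $\calH_\CC$ is then connected. Therefore the sequence
\begin{equation}\label{E:exact}
 0\to H^1(F,\FF_2)\to H^1(\calH,\FF_2)\to H^1(\calH_\CC,\FF_2)
\end{equation}
is exact.

Applied to the universal family, the formula for $\delta$ defines a class $\delta_\calH\in H^1(\calH,\FF_2)$. We claim that it vanishes on $\calH_\CC$. A loop in $\calH(\CC)$ gives a surface bundle $M\to S^1$ with a symplectic local system $E$ such that $H^0(\Sigma,E)=0$. In the notation of Lemma~\ref{L:torus}, the value of $\delta_\calH$ on this loop is $\sn(u)+\langle\theta(E),[M]\rangle$. By that lemma and Proposition~\ref{P:finite},
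\[
 \det b+\sn(u)\ =\ \sigma(M,E)\ =\ \langle\theta(E),[M]\rangle.
\]
For the constant loop we have $u=1$, and $\theta(E)$ is pulled back from $\Sigma$, hence zero. So $\det b$ is a square, which gives $e(X_\eta,V)=0$. For an arbitrary loop the same equality then proves the claim.

By \eqref{E:exact}, $\delta_\calH$ is the pullback of a class $\delta_0\in H^1(F,\FF_2)$. Evaluating at the $F((t))$-point $Z_{g'}$ shows that $\delta_0=0$. Evaluating at $X_\eta$ then shows that $\delta(X_\eta,V)=0$. By Subsection~\ref{SS:enlarge}, this proves \eqref{E:goal}. \hfill$\square$

\section{Applications}\label{S:appl}

\subsection{Proof of Corollary~\ref{C:top}}
The class $c(\gre)$ is dual to the Euler class of the orthogonal complement of a nowhere vanishing vector field. Its reduction modulo $2$ is thus dual to $w_{d-1}(M)$, and (i) follows from Theorem~\ref{T:loc} and Lemma~\ref{L:torus}(i). Statement (ii) follows from the homotopy invariance of the Stiefel-Whitney classes.

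In (iii) we may take $Y=\emptyset$. On a spin manifold $v_i=0$ unless $4$ divides $i$, so $w_{4k}=v_{2k}^2=0$ for odd $k$. Applying the theorem to the tautological local system over the function field of a family, we see that $\rho_\gre$ is the square of a rational function. On such a family the factors $R$ and $\det\Mon_E(c(\gre))=\pm1$ in \eqref{E:BK} are constant. This gives the statement about $\tau_\nabla$. \hfill$\square$

\subsection{Proof of Theorem~\ref{T:L}}
In this proof we write square classes multiplicatively, and we set $H^i=H^i(\bar X,V)$. By the definition of the spinor norm,
\[
 \det(1-\Fr\,|\,H^1)\ \equiv\ \det b\cdot\sn(\Fr\,|\,H^1).
\]
The module $H^2$ is dual to $H^0$. Hence
\[
 \det(1-\Fr\,|\,H^0)\cdot\det(1-\Fr\,|\,H^2)\ \equiv\ (-1)^{\dim H^0}\det(\Fr\,|\,H^0).
\]
By the second equality in \eqref{E:goal}, we get $L(X,V)\equiv\sn(\Fr|H^1)\cdot\det(\Fr|H^0)$. It remains to evaluate \eqref{E:curve} on $\Fr$, noting that $\kappa(\Fr)$ is the class of $q$. \hfill$\square$

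\subsection{Proof of Corollary~\ref{C:Artin}}
Let $\lambda$ be a prime of $K$ with residue field $\Lam$. For all but finitely many $\lambda$, the reduction of $\alpha$, twisted by the character of the ground field which sends $\Fr$ to $q^{-1/2}$, is a symplectic sheaf $V$. If $\lambda$ does not divide $q|G|$, the characteristic polynomials of $\Fr$ on $H^i(\bar X,V)$ are the reductions of the corresponding polynomials over $K$. The latter do not vanish at $1$: for $i=0,2$ because their roots have absolute value $q^{\mp1/2}$, and for $i=1$ by assumption. So for almost all $\lambda$ Theorem~\ref{T:L} applies, and $L(X,V)$ is the reduction of $L(\alpha,\frac12)$.

The twist changes $\theta$ only by a class pulled back from the ground field. Hence the square class of this reduction is $\int_X\alpha^*\theta$. In case (i) it is zero. In case (ii) it equals $\langle\theta,[Y]\rangle$, which by Proposition~\ref{P:finite} is the reduction of $\sigma(Y,K^{2r})$ for almost all $\lambda$. An element of $K^*$ which is a square modulo almost all primes is a square, and both statements follow. \hfill$\square$

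\end{document}
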